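# The final size of the $H$-free process

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every strictly 2-balanced graph $H$ we determine the number of edges, and every vertex degree, in the final graph of the $H$-free process, with relative error $n^{-c}$. We also determine its small subgraph counts. The leading constant was previously known only for the triangle, and the precision is new even there. These results follow from a general theorem on random greedy independent sets in hypergraphs.

## 1. Introduction

The *$H$-free process* examines the edges of $K_n$ in random order and keeps each one unless it completes a copy of $H$. Let $G$ be the final graph. The graph $H$ is *strictly 2-balanced* if $v_H,e_H\ge3$ and $m_2(H):=(e_H-1)/(v_H-2)$ exceeds the same ratio for every proper subgraph on at least three vertices. Cliques and cycles are examples.

### Previous results

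Following Erdős, Suen and Winkler [5], Osthus and Taraz [11] determined $e(G)$ up to logarithmic factors. Bohman [2] found its order for $K_3$. Bohman and Keevash [3] proved that all degrees are at least a constant times $n^{1-1/m_2(H)}(\log n)^{1/(e_H-1)}$, and conjectured a matching upper bound. This was proved for $K_4$ and for cycles by Warnke, Wolfovitz and Picollelli [12, 16, 18]. A recent preprint of He [7] proves it for all strictly 2-balanced $H$. These results leave a constant factor undetermined.

An asymptotic formula was known only for $K_3$. Bohman and Keevash [4], and independently Fiz Pontiveros, Griffiths and Morris [6], proved that in this case $e(G)=(\frac1{2\sqrt2}+o(1))n^{3/2}\sqrt{\log n}$.

Subgraph counts in the early part of the process were found by Wolfovitz [17] for $K_3$, and in [3] for general $H$. The fixed graphs that occur in the final graph were determined for $K_3$ in [4].

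### New results

Define $\Phi_k$ by $\int_0^{\Phi_k(x)}e^{t^k}\,\mathrm dt=x$. Then, as $x\to\infty$,
$$\Phi_k(x)^k=\log x+(1-1/k)\log\log x+\log k+o(1).\tag{1}$$
The function $\Phi_2$ is the one in [17]. An event holds *with overwhelming probability* (w.o.p.) if its failure probability decays faster than any fixed power of the number of vertices.

**Theorem 1.** *Let $H$ be strictly 2-balanced and $k=e_H-1$. Let $D$ be the number of copies of $H$ containing a given edge of $K_n$, and put $\pi=D^{-1/k}\Phi_k(D^{1/k})$.*

*(a) For some $c>0$, w.o.p. every vertex of $G$ has degree $(1+O(n^{-c}))\pi n$. In particular,*
$$e(G)=\Big(\frac12+o(1)\Big)\left(\frac{(v_H-2)\operatorname{aut}(H)}{2e_H(e_H-1)}\,\log n\right)^{1/(e_H-1)}n^{2-1/m_2(H)}.$$

*(b) For every fixed $H$-free graph $F\subseteq K_n$ we have $\Pr(F\subseteq G)\sim\pi^{e_F}$. If $e_J/v_J\le m_2(H)$ for all subgraphs $J$ of $F$, then with high probability $G$ contains $(1+o(1))n^{v_F}\pi^{e_F}/\operatorname{aut}(F)$ copies of $F$. Otherwise, with high probability, it contains none.*

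For example, the $K_4$-free process ends with $(\frac12+o(1))n^{8/5}(\frac45\log n)^{1/5}$ edges. The triangle-free process ends with
$$\frac{n^{3/2}}{2\sqrt2}\sqrt{\log n+\log\log n+\log2+o(1)}\quad\text{edges.}$$

For the general theorem, let $\mathcal H$ be a $D$-regular $r$-uniform hypergraph on a set $V$ of $N$ vertices, where $r=k+1\ge3$. The *random greedy independent set* $I$ is built by repeatedly adding a uniformly random vertex that completes no edge, until no such vertex remains. Put
$$p=D^{-1/k},\qquad \pi=p\,\Phi_k(1/p).$$
Let $\Delta_\ell$ be the largest number of edges containing a given $\ell$-set. Let $\Gamma$ be the maximum, over distinct $x,y\in V$, of the number of $k$-sets $A$ such that $A+x$ and $A+y$ are both edges. Let $K$ be the symmetric stochastic matrix with zero diagonal and $K(e,f)=\operatorname{codeg}(e,f)/(kD)$ for distinct $e,f\in V$.

**Theorem 2.** *Fix $r\ge3$, $\gamma>0$, a finite set $\Lambda\subset[0,1]$ and a positive integer $f_0$. There is $c>0$ such that the following holds. Suppose that*

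* **(H1)** *$\Delta_\ell\,p^{r-\ell}\le N^{-\gamma}$ for $2\le\ell\le k$, and $\Gamma\le N^{-\gamma}D$;*
* **(H2)** *every eigenvalue of $K$ is within $N^{-\gamma}$ of $\Lambda$.*

*(a) If $T\subseteq V$ and $p|T|\ge N^\gamma$, then w.o.p. $|I\cap T|=(1+O(N^{-c}))\pi|T|$. This includes $T=V$.*

*(b) If $F\subseteq V$ is independent and $|F|\le f_0$, then $\Pr(F\subseteq I)=(1+O(N^{-c}))\pi^{|F|}$.*

Condition (H1) is that of Bennett and Bohman [1]. They proved a lower bound of order $\pi N$ and left the upper bound open. Schillewaert and Verstraëte [13] recently used a different process to show that maximal independent sets of size $(1+o(1))\pi N$ exist. Theorem 2 concerns the unmodified greedy process. Section 7 applies it also to forbidden hypergraphs, arcs and arithmetic progressions. We do not decide whether (H2) can be dropped.

### Method and credit

Sections 3 and 4 follow the process until only about $pN^{1+\varepsilon}$ vertices remain available. The errors in the degrees satisfy an approximately linear system with random matrix coefficients. We track these matrices in operator norm and reduce the system to scalar systems, one for each $\lambda\in\Lambda$. Each scalar system has only polynomial growth because $\lambda\ge0$. This replaces the triangle-specific self-correction arguments of [4, 6].

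Section 5 treats the end of the process by a branching argument in the tradition of Spencer [14] and Wolfovitz [17]. Its plan comes from the work of OpenAI [10] and Keevash [8] on triangle removal: freeze the process, compare an ordered backward query (see also [19]) with an independent tree, prove stability by interpolation, and bound collisions. We use their interpolation idea in Section 4 as well. No theorem from these papers is needed in the proof.

## 2. Notation and a counting lemma

Put
$$C_0=8k+2+24k^22^k,\quad L=C_0+f_0+3,\quad \varepsilon=\frac{\gamma}{20kL},\quad m=\frac{100}\varepsilon,$$
$$d=N^\varepsilon,\qquad\delta=d^{-1/8},\qquad\beta=\delta^4,\qquad\kappa=d^{1/(16k)}.$$
Thus $N^{1/m}=d^{1/100}$ and $\kappa\delta\le\sqrt\delta$. We always take $N$ large.

We write $X\lesssim Y$, or $X=\tilde O(Y)$, if $|X|\le(\log N)^{O(1)}Y$. For vectors this is meant in each coordinate. A *bounded* set has size $O(1)$, and implied constants may depend on that size.

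The $\ell^u$ norm and its operator norm are both written $\|\cdot\|_u$, and $\|\cdot\|=\|\cdot\|_2$. By the Riesz–Thorin theorem, for $u\ge2$,
$$\|M\|_u\le\|M\|_1^{1/u}\|M\|_\infty^{1-1/u},\qquad \|M\|_u\le\|M\|^{2/u}\|M\|_\infty^{1-2/u}.\tag2$$

By (H1), $p\le N^{-\gamma}$ and $K(e,f)\le pN^{-\gamma}$. Hence $pN\ge N^\gamma$. We may assume $0\in\Lambda$. Fix a polynomial taking the value $\sqrt\lambda$ at each $\lambda\in\Lambda$, and let $S$ be this polynomial evaluated at $K$. It has no constant term, so
$$\|S\|_\infty=O(1),\qquad |S(e,f)|,\ |S^2(e,f)|=O(pN^{-\gamma}),\qquad\|K-S^2\|=O(N^{-\gamma}).\tag3$$

Let $P_\lambda$ $(\lambda\in\Lambda)$ be the Lagrange polynomials for $\Lambda$. They sum to $1$, and $(x-\lambda)P_\lambda(x)$ vanishes on $\Lambda$. Suppose $M$ is symmetric, $\|M\|_\infty=O(1)$, and the spectrum of $M$ is within $\tilde O(\sqrt\delta)$ of $\Lambda$. Then (2) gives
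$$\|P_\lambda(M)\|_m=O(1),\qquad\|P_\lambda(M)(M-\lambda)\|_m\lesssim\delta^{1/m}.\tag4$$

An edge $h$ meeting a set $R$ is *exceptional for $R$* if $h\not\subseteq R$ and one of the following holds:

* $|h\cap R|\ge2$;
* $R\cup h$ contains an edge $h'\ne h$ with $h'\not\subseteq R$.

**Lemma 3.** *For bounded $R$ we have $\sum_{h:\,h\cap R\neq\emptyset}p^{|h\setminus R|}=O(1)$. The exceptional edges contribute $O(N^{-\gamma})$ to this sum.*

*Proof.* Edges with $|h\cap R|\in\{1,r\}$ contribute $O(1)$. The others contribute $O(N^{-\gamma})$ by (H1).

It remains to count exceptional edges with $h\cap R=\{e\}$. Put $\ell=|h'\cap R|$, so $1\le\ell\le k$. If $\ell=1$, then $h'=h-e+x$ with $x\in R-e$, giving $O(\Gamma)$ choices for $h$. If $\ell\ge2$, there are $O(\Delta_\ell)$ choices for $h'$, and then $O(\Delta_{r-\ell+1})$ choices for $h\supseteq(h'\setminus R)+e$. Both counts are $O(N^{-\gamma}D)$, and each such $h$ contributes $1/D$. ∎

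## 3. The process in continuous time

Put $q=q(t)=e^{-t^k}$ and $a=a(t)=q(t)/p$. Define $t_*$ by $a(t_*)=d$, so $t_*\le\log N$.

Let $I_t$ be the set chosen by time $t$. Let $\Omega_t$ be the set of *open* vertices, those $e\notin I_t$ for which $I_t+e$ is independent. On $[0,t_*]$ we choose each open vertex at rate $1/a(t)$. This is a time change of the greedy process. We identify a set with its diagonal projection matrix, and put $\Theta=\Omega_t/q(t)$.

An edge is *live* if it lies in $I_t\cup\Omega_t$. A *$j$-edge* is a live edge with exactly $j+1$ open vertices; necessarily $1\le j\le k$. For open $e$, let $X_j(e)$ count the $j$-edges containing $e$, and put
$$Z_j(e)=\frac{X_j(e)}{a^j}-\binom kjt^{k-j}.$$
Set $Z_j(e)=0$ if $e$ is not open. At time $0$ all $Z_j$ vanish. Quantities indexed by $k+1$ are zero.

For open $e$, let $\Pi_e$ consist of $e$ and the open vertices sharing a 1-edge with $e$. Choosing $x$ removes exactly $\Pi_x$ from $\Omega_t$. Also $e\in\Pi_x$ if and only if $x\in\Pi_e$.

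### 3.1 The stopping time

Divide $[0,t_*]$ into $O(1)$ deterministic *stages* $[t_i,t_{i+1}]$ with $q(t_i)/q(t_{i+1})\le\kappa$. At a time $t\ge t_i$, an *$(i,j)$-pattern at $e$* is a pair $(h,B)$ in which $h\ni e$ is an edge and
$$B\subseteq (h-e)\cap\Omega_{t_i},\qquad|B|=j,\qquad h\setminus(B+e)\subseteq I_t.$$
If $e$ is open and lies in a $j$-edge at some time in $[t_i,t]$, then that edge gives such a pattern.

For $x\ne e$, let $\nu_{ij}(e,x)$ count these patterns with $x\in B$. For any $x$, let $\nu'_{ij}(e,x)$ count those for which there are distinct $f\in B$, $f'\in B+x$ and an edge $h'\neq h$ with $\{f,f'\}\subseteq h'\subseteq\{f,f'\}\cup I_t$.

Let $\tau$ be the infimum, capped at $t_*$, of the times $t$ at which one of these conditions fails:

* **(S1)** $|Z_j(e)|\le\delta$ for all $j,e$.
* **(S2)** For all stages with $t_i\le t$, and all $j,e,x$,
$$\nu_{ij}(e,x)\le\beta\,a(t_{i+1})^{\max(j-1,1)},\qquad \nu'_{ij}(e,x)\le\beta\,a(t_{i+1})^j.$$

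For $t<\tau$ in stage $i$ we have three consequences.

**(C1)** For open $e$, we have $|\Pi_e|=a(kt^{k-1}+Z_1(e)+O(\beta))$. Indeed, $\nu'_{i1}(e,e)$ bounds the number of 1-edges at $e$ that share their open pair with another 1-edge, and $\beta a\ge1$.

**(C2)** If $x$ is open and $e\ne x$, then $O(\beta a^j)$ of the $(i,j)$-patterns at $e$ have $B\cap\Pi_x\neq\emptyset$. Those with $x\in B$ are counted by $\nu_{ij}(e,x)$. The others have $x\notin h$ and are counted by $\nu'_{ij}(e,x)$. In particular, $|\Pi_e\cap\Pi_x|=O(\beta a)$ for distinct open $e,x$.

**(C3)** Let $e$ be open and $j\ge2$. At most $\beta a^{j-1}$ of the $j$-edges at $e$ contain a given open $x\ne e$. At most $\beta a^j$ of them contain distinct open $f,f'$ with $f'\in\Pi_f$. These bounds come from $\nu_{ij}(e,x)$ and $\nu'_{ij}(e,e)$ respectively.

### 3.2 Martingales

Suppose a quantity moves smoothly between choices and jumps by $J_x=J_x(t)$ if $x$ is chosen. Its *drift* is its derivative plus $a^{-1}\sum_xJ_x$, where $x$ ranges over the open vertices. Its *martingale part* $M$ is the sum of its jumps minus $\int a^{-1}\sum_xJ_x\,\mathrm dt$. The next lemma is a crude form of the matrix Freedman inequality [15].

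**Lemma 4.** *Let the $J_x$ be symmetric matrices of order at most $N$, possibly scalars. Start $M$ at a deterministic time $s$, and let $b>0$ be determined at time $s$. Suppose that w.o.p., for $s\le t<\tau$,*
$$\|J_x\|\le b,\qquad\Big\|a^{-1}\sum_xJ_x^2\Big\|\le b^2.$$
*Then w.o.p. $\|M(t)\|\lesssim b$ for $s\le t\le\tau$.*

*Proof.* Stop when a hypothesis first fails. The Golden–Thompson inequality gives
$$\operatorname{tr}e^{(M+J_x)/b}\le\operatorname{tr}\big[e^{M/b}(1+J_x/b+J_x^2/b^2)\big].$$
In the drift of $\operatorname{tr}e^{M/b}$, the linear term cancels against the compensator. So $e^{-t}\operatorname{tr}e^{M/b}$ is a supermartingale. The largest eigenvalue of $M$ therefore reaches $b\log^2N$ with probability at most $Ne^{t_*-\log^2N}$. The same applies to $-M$. ∎

Let $\operatorname{abs}$ denote the entrywise absolute value. Since $\|\sum J_x^2\|\le\max\|J_x\|_\infty\,\|\sum\operatorname{abs}J_x\|_\infty$, Lemma 4 gives
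$$\|J_x\|_\infty\lesssim\beta b\ \text{ and }\ \Big\|a^{-1}\sum_x\operatorname{abs}J_x\Big\|_\infty\lesssim b\quad\Longrightarrow\quad\|M\|\lesssim\delta^2b\ \text{ w.o.p.}\tag5$$

**Lemma 5 (sampling).** *Let $s\le s'$ be deterministic. Let $b>0$ and positive semidefinite matrices $\Xi_e$ $(e\in V)$, of order at most $N$, be determined at time $s$. Put $\Xi(t)=q(t)^{-1}\sum_{e\in\Omega_t}\Xi_e$. Suppose that $\|\Xi(s)\|\le b$ and that w.o.p.*
$$\Big\|q^{-1}\sum_{e\in\Pi_x}\Xi_e\Big\|\lesssim\delta b$$
*for all open $x$ and $s\le t<\min(s',\tau)$. Then w.o.p. $\|\Xi(t)-\Xi(s)\|\lesssim\sqrt\delta\,b$ for $s\le t\le\min(s',\tau)$.*

*Proof.* Stop if $\|\Xi\|$ exceeds $2b$. By (C1), the drift $q^{-1}\sum_{e\in\Omega_t}(kt^{k-1}-|\Pi_e|/a)\Xi_e$ lies between $\pm O(\delta)\Xi(t)$ in the semidefinite order. The jumps are negative semidefinite, so
$$a^{-1}\sum_xJ_x^2\preceq\tilde O(\delta b)\,a^{-1}\sum_x(-J_x)\preceq\tilde O(\delta b)\,\Xi(t).$$
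Lemma 4 gives the bound for the stopped process. That bound shows that w.o.p. the extra stopping does not occur. ∎

Since $|\Pi_x|\lesssim q/p$, (3) gives
$$q^{-1}\|S\Pi_x\|_\infty\lesssim N^{-\gamma}.\tag6$$
By (2), also $q^{-1}\|S\Pi_xS\|\lesssim N^{-\gamma}$. Apply Lemma 5 from time $0$ three times: with $\Xi_e=|S(g,e)|$ for each $g\in V$, with $\Xi_e=S\mathbf 1_e\mathbf 1_e^{\mathsf T}S$, and with $\Xi_e=\mathbf 1[e\in T]$ for $T$ as in Theorem 2. We find that w.o.p., for $t\le\tau$,
$$\|S\Theta\|_\infty=O(1),\qquad\|S\Theta S-S^2\|\lesssim\sqrt\delta,\qquad|T\cap\Omega_t|=(1+\tilde O(\sqrt\delta))\,q|T|.\tag7$$
Thus $\|\Omega_tS\|_1=O(q)$, while $\|S\Theta\|_1=O(1/q)$. By (2),
$$\|\Omega_tS\|_m=O(q^{1/m}),\qquad\|S\Theta\|_m=O(q^{-1/m}).\tag8$$

### 3.3 Upper bounds for configurations

**Lemma 6.** *Let $s\le t_*$ be deterministic.*

*(i) For disjoint bounded sets $A,B$, we have $\Pr(\tau\ge s,\ A\subseteq I_\tau,\ B\subseteq\Omega_s)\lesssim p^{|A|}q(s)^{|B|}$.*

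*(ii) Let $\mathcal F$ be a family of pairs of bounded sets, with repetitions allowed, and let $R_0$ be bounded. Suppose that for every bounded $R\supseteq R_0$,*
$$\sum_{(A,B)\in\mathcal F}p^{|A\setminus R|}q(s)^{|B\setminus(A\cup R)|}=O(\mu).$$
*Then w.o.p. either $\tau<s$, or at most $d^{1/4}\mu$ members of $\mathcal F$ have $A\subseteq I_\tau$ and $B\subseteq\Omega_s$.*

*Proof.* (i) For $e\in A$, let $\Psi_e(t)$ equal $1$ if $e$ is chosen, $(t_*-t)/a(t)$ if $e$ is open, and $0$ otherwise. For $e\in B$, let $\Psi_e(t)=\mathbf 1[e\in\Omega_t]\,q(s)/q(t)$, frozen at time $s$. Put $\Psi=\prod_e\Psi_e$.

Let $E$ be the set of open vertices of $A\cup B$ whose factors are not frozen. The derivative of $\Psi$ is
$$|E|kt^{k-1}\Psi-a^{-1}\sum_{x\in A\cap E}\ \prod_{e\ne x}\Psi_e .$$
By (C1) and (C2), vertices of $\bigcup_{e\in E}\Pi_e$ are chosen at total rate $|E|kt^{k-1}+O(\delta)$. Such a choice $x$ sends $\Psi$ to zero unless $x\in A\cap E$. In that case the new value is at most $\prod_{e\neq x}\Psi_e$. So the drift is at most $O(\delta)\Psi$, and $\mathbb E\Psi(\tau)\le2\Psi(0)$. On the event in question, $\Psi(\tau)=1$.

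(ii) Expand the $u$th moment of the count on $\{\tau\ge s\}$, for fixed $u$. Apply (i) to each term. Since $p\le q(s)$, we may charge each vertex according to the first pair in which it occurs. Sum over the pairs from last to first, taking $R$ to be the union of $R_0$ and the earlier pairs. The moment is $\tilde O(\mu^u)$. Markov's inequality with $u$ arbitrarily large gives the claim. ∎

**Lemma 7.** *W.o.p. (S2) holds at time $\tau$.*

*Proof.* Use Lemma 6(ii) with $s=t_i$ and $R_0=\{e,x\}$. Write $a_i=a(t_i)$.

For $\nu_{ij}$, a pattern contributes at most $a_i^{|B\setminus R|}p^{|h\setminus R|}$, where $|B\setminus R|\le j-1$ and $|h\cap R|\ge2$. By Lemma 3 we may take $\mu=1+N^{-\gamma}a_i^{j-1}$.

For $\nu'_{ij}$, a pattern together with $f,f',h'$ contributes at most
$$a_i^{|B\setminus R|}\,p^{|h\setminus R|}\,p^{|h'\setminus(R\cup h)|}.$$
The terms with $h\subseteq R$ sum to $O(1)$. Suppose $h\not\subseteq R$ and $h$ is not exceptional for $R$. Then $h\cap R=\{e\}$, so $f\notin R$, and hence $h'\not\subseteq R\cup h$. As $f,f'\in R\cup h$, the edge $h'$ is exceptional for $R\cup h$. So we may take $\mu=1+N^{-\gamma}a_i^j$.

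Finally, $a_i\le\kappa a_{i+1}$, $a_{i+1}\ge d$ and $N^{-\gamma}\kappa^k\le1/d$. Since $d^{-3/4}=o(\beta)$, a union bound gives (S2). ∎

## 4. Stability up to time $t_*$

For distinct open $e,f$, let $G_j(e,f)$ be $a^{-j}$ times the number of $j$-edges containing both. All other entries of $G_j$ are zero. The row sum at an open $e$ is $jX_j(e)/a^j$. Put
$$c_j(t)=j\binom kjt^{k-j},\qquad\widetilde K=\Omega_tS^2\Theta,\qquad W_j=G_j-c_j\widetilde K.$$
These matrices are symmetric. Note that
$$c_j'=jc_{j+1},\qquad\sum_{j=1}^kc_j(t)y^{j-1}=k(t+y)^{k-1}.\tag9$$
By (7), $\|\widetilde K\|_\infty=O(1)$. Hence $\|W_j\|_\infty\lesssim1$ whenever (S1) holds.

**Lemma 8.** *W.o.p. $\|W_j(t)\|\lesssim\sqrt\delta$ for all $j$ and all $t\le\tau$. Consequently $\|W_j(t)\|_m\lesssim\delta^{1/m}$ at each such time at which (S1) holds.*

*Proof.* Fix a stage with $t_i<\tau$, and let $t_i\le t\le\min(t_{i+1},\tau)$. Write $a_i=a(t_i)$ and $U_j=aW_j$. On pairs of open vertices, $U_j=aG_j-c_jS^2/p$.

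*Step 1: errors created during the stage.* We follow the $(e,f)$ entry only while $e$ and $f$ are open. Thus we count only choices $x\notin\Pi_e\cup\Pi_f$.

By (C1) and (C2), such choices remove a given $j$-edge through $e,f$ at rate $(j-1)kt^{k-1}+O(\delta)$. The main term cancels the derivative of the factor $a^{1-j}$ in $aG_j$. A $(j+1)$-edge through $e,f$ becomes a $j$-edge at rate $j/a$, apart from the edges in the second bound of (C3). Using $c_j'=jc_{j+1}$, the drift of $U_j$ is therefore $jU_{j+1}$ plus a symmetric matrix of $\infty$-norm $\tilde O(\delta a)$.

By (C2) and (C3), the jumps satisfy $\|J_x\|_\infty=O(\beta a)$. The rates just computed give $\|a^{-1}\sum_x\operatorname{abs}J_x\|_\infty\lesssim a$. So (5) gives, w.o.p.,
$$U_j(t)=\Omega_t\Big(U_j(t_i)+j\int_{t_i}^tU_{j+1}(s)\,\mathrm ds+E_j(t)\Big)\Omega_t,\qquad\|E_j(t)\|\lesssim\delta a_i.$$
The sets $\Omega_t$ decrease. Substituting repeatedly for $U_{j+1},U_{j+2},\dots$ yields
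$$\|U_j(t)\|\lesssim\max_l\|\Omega_tU_l(t_i)\Omega_t\|+\delta a_i.\tag{10}$$

*Step 2: errors inherited from earlier stages.* Let $W=W_l(t_i)$. We claim that $\|W\Pi_x\|\lesssim\delta^2$ for every $x$ that is open at a time $t<\tau$ in the stage.

By (C2) and (3), every row of $W\Pi_x$ except row $x$ has absolute sum $\tilde O(\beta)$. All absolute column sums are $\tilde O(1)$. By (2), these rows form a matrix of norm $\tilde O(\sqrt\beta)$. Row $x$ has absolute sum $\tilde O(1)$, and its entries are $\tilde O(\beta)$ by (S2) and (3). So it too has norm $\tilde O(\sqrt\beta)$. This proves the claim.

Let $|W|=(W^2)^{1/2}$, and apply Lemma 5 on this stage with
$$\Xi_e=q(t_i)\,|W|^{1/2}\mathbf 1_e\mathbf 1_e^{\mathsf T}|W|^{1/2},\qquad b=\|W\|+\kappa\delta.$$
Here $\Xi(t_i)=|W|$. The jumps have norm at most
$$\kappa\,\|\Pi_x|W|\Pi_x\|\le\kappa\|W\Pi_x\|\lesssim\delta b.$$
Hence w.o.p. $\|\Xi(t)\|\le2b$. Since $-|W|\preceq W\preceq|W|$,
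$$\|\Omega_tU_l(t_i)\Omega_t\|\le a_i\,\|\Omega_t|W|\Omega_t\|=a(t)\,\|\Xi(t)\|\le2a(t)b.$$

Together with (10), this gives $\|W_j(t)\|\lesssim\max_l\|W_l(t_i)\|+\kappa\delta$. At time $0$ we have $W_k=k(K-S^2)$ and $W_j=0$ for $j<k$. There are $O(1)$ stages, so $\|W_j(t)\|\lesssim\kappa\delta\le\sqrt\delta$ throughout. The last assertion follows from (2). ∎

**Lemma 9.** *Let $0\le\lambda\le1$. Suppose that bounded vector-valued functions satisfy*
$$v_j(t)=F_j(t)+\int_0^t\big((j+1)v_{j+1}-\lambda c_jv_1\big)\,\mathrm ds\qquad(1\le j\le k)$$
*on an initial segment of $[0,t_*]$. Then $\|v_j(t)\|_m\lesssim\max_l\sup_{s\le t}\|F_l(s)\|_m$.*

*Proof.* By variation of constants, it suffices to treat scalar solutions of $v_j'=(j+1)v_{j+1}-\lambda c_jv_1$ with all $|v_j(s)|\le1$, and show that they are $\tilde O(1)$ on $[s,t_*]$.

Put $w(t,x)=\sum_jjv_j(t)(x-t)^{j-1}$. Then $w(t,t)=v_1(t)$, and (9) gives
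$$\partial_tw(t,x)=-\lambda v_1(t)\,\partial_x\big[k(x-t)x^{k-1}\big].$$
Let $u(t)=\int_s^t(t-z)v_1(z)\,\mathrm dz$, so that $u''=v_1$. Integrate the last display from $s$ to $t$ and set $x=t$. This gives $u''=w(s,t)-\lambda k(t^{k-1}u)'$, and therefore
$$u'+\lambda kt^{k-1}u=\int_s^tw(s,x)\,\mathrm dx=\tilde O(1).$$
Since $\lambda\ge0$ and $u(s)=0$, we get $u=\tilde O(1)$. The same bound follows for $u'$, and then for $u''=v_1$. The remaining $v_j$ are bounded by downward induction on $j$. ∎

**Proposition 10.** *W.o.p. $\tau=t_*$, and (S1) and (S2) hold at time $t_*$.*

*Proof.* Follow $Z_j(e)$ while $e$ is open, counting only choices $x\notin\Pi_e$. By (C1) and (C2), a $j$-edge with open set $B+e$ is removed at rate
$$a^{-1}\Big|\bigcup_{f\in B}\Pi_f\setminus\Pi_e\Big|=jkt^{k-1}+\sum_{f\in B}Z_1(f)+O(\beta).$$
By (C3), new $j$-edges at $e$ appear at rate $((j+1)X_{j+1}(e)+O(\beta a^{j+1}))/a$. So the drift of $Z_j(e)$ is
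$$(j+1)Z_{j+1}(e)-(G_jZ_1)(e)+\tilde O(\beta).$$
The jumps are $O(\beta)$, and $a^{-1}\sum_x|J_x|\lesssim1$. Put $Y_j=S\Theta Z_j$, so that $G_jZ_1=c_j\Omega_tSY_1+W_jZ_1$. By (5), w.o.p. for $t\le\tau$,
$$Z_j(t)=\Omega_t\int_0^t\big((j+1)Z_{j+1}-c_j\Omega_sSY_1-W_jZ_1\big)\,\mathrm ds+\tilde O(\delta^2).\tag{11}$$

Next follow $Y_j$, counting all choices. For open $e$, the drift of $Z_j(e)/q$ is $1/q$ times the drift above, plus
$$q^{-1}\big(kt^{k-1}-|\Pi_e|/a\big)Z_j(e)=O(\delta^2/q).$$
By (6) and (7), each coordinate of $Y_j$ has jumps $\tilde O(\beta)$, and $a^{-1}\sum_x|J_x|\lesssim1$. So w.o.p. for $t\le\tau$,
$$Y_j(t)=\int_0^t\big((j+1)Y_{j+1}-c_jS\Theta S\,Y_1-S\Theta W_jZ_1\big)\,\mathrm ds+\tilde O(\delta^2).\tag{12}$$

Define
$$\mathbf z=\max_j\sup_{t\le\tau}\|Z_j(t)\|_m,\qquad\mathbf y=\max_j\sup_{t\le\tau}q(t)^{1/m}\|Y_j(t)\|_m.$$
By (2), (3), (4) and (7), we have $\|P_\lambda(S^2)(S\Theta S-\lambda)\|_m\lesssim\delta^{1/m}$. Apply $P_\lambda(S^2)$ to (12). By (8) and Lemma 8, the vectors $v_j=P_\lambda(S^2)Y_j$ satisfy the system of Lemma 9 with
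$$\sup_{s\le t}\|F_j(s)\|_m\lesssim q(t)^{-1/m}\delta^{1/m}(\mathbf y+\mathbf z)+N^{1/m}\delta^2.$$
Applying that lemma and summing over $\lambda$ gives
$$\mathbf y\lesssim\delta^{1/m}(\mathbf y+\mathbf z)+N^{1/m}\delta^2.$$
From (11), (8) and Lemma 8, downward induction on $j$ gives
$$\mathbf z\lesssim\mathbf y+\delta^{1/m}\mathbf z+N^{1/m}\delta^2.$$
Since $\delta^{1/m}$ is a fixed negative power of $N$, we conclude that $\mathbf z\lesssim N^{1/m}\delta^2$. In particular $\mathbf z<\delta/2$.

Thus (S1) holds strictly at time $\tau$, and (S2) holds then by Lemma 7. If $\tau<t_*$, both conditions would persist slightly beyond $\tau$, contradicting its definition. ∎

## 5. The end of the process

Write $\Omega=\Omega_{t_*}$. From now on $X_j,G_j,W_j,\Theta$ and $\widetilde K$ are evaluated at $t_*$.

Let $\mathcal G$ be the hypergraph on $\Omega$ with one edge $h\cap\Omega$ for each live edge $h$. Multiple edges are kept distinct. Give the vertices of $\Omega$ independent uniform labels in $[0,1]$. The rest of the process is the greedy algorithm on $\mathcal G$, run in increasing order of labels.

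### 5.1 Short walks

A *walk* of length $n$ in $\mathcal G$ is a sequence $v_0,g_1,v_1,\dots,g_n,v_n$, where $v_{i-1},v_i$ are distinct vertices of the edge $g_i$, and $g_i\ne g_{i+1}$. Its $i$th *step* is $(v_{i-1},g_i,v_i)$.

A *clash from $(u,v)$* is a pair of distinct walks, starting at $u$ and $v$, that have the same last vertex but do not have the same last step. We allow $u=v$, and one walk may have length $0$. A clash is *short* if both lengths are at most $2L$.

**Lemma 11.** *Let $T$ and $F$ be as in Theorem 2.*

*(i) W.o.p., for all $u,v\in\Omega$, there are at most $d$ walks of length $L$ from $u$ to $v$, and at most $d$ short clashes from $(v,v)$.*

*(ii) W.o.p. at most $d^{-3}|T\cap\Omega|$ vertices $v\in T\cap\Omega$ have a short clash from $(v,v)$.*

*(iii) The probability that $F\subseteq I_{t_*}\cup\Omega$ and there is a short clash from some $(u,v)\in(F\cap\Omega)^2$ is $O(N^{-\gamma/2}p^{|F|})$.*

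*Proof.* By Proposition 10 we may restrict to $\tau=t_*$. Let $R$ be bounded. Consider a walk of length $L$ with both ends in $R$, or a short clash with both starting points in $R$. List the distinct edges $h_1,h_2,\dots$ of $\mathcal H$ that it uses, in order of first use. There are at most $4L$ of them, and each list supports $O(1)$ walks or clashes. Put $R_i=R\cup h_1\cup\dots\cup h_{i-1}$. Each $h_i$ meets $R_i$.

Each $h_i$ has two distinct vertices, each of which lies in $R$ or in another listed edge. If $h_i$ is the last edge of both walks of a clash, take their two penultimate vertices. Otherwise take the ends of any step through $h_i$.

Suppose the list is not contained in $R$, and take the last $i$ with $h_i\not\subseteq R_i$. Either $|h_i\cap R_i|\ge2$, or a vertex of $h_i\setminus R_i$ lies in a later edge, which is contained in $R_i\cup h_i$. In both cases $h_i$ is exceptional for $R_i$.

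All vertices used must be chosen or open, and $q(t_*)=pd$. By Lemma 3, the structures not contained in $R$ therefore contribute
$$O(d^{4kL}N^{-\gamma})=O(N^{-4\gamma/5})\tag{13}$$
to the sum in Lemma 6(ii). Those contained in $R$ contribute $O(1)$. This proves (i), with $\mu=1$.

For (ii), we also sum over starting points $v\in T\setminus R$. Each has weight $pd$, and we apply (13) to $R+v$. A clash contained in $R+v$ requires an edge $h$ with $h\setminus R=\{v\}$. By Lemma 3, such clashes contribute $O(dN^{-\gamma})$ in total. So we may take $\mu=1+pd|T|N^{-4\gamma/5}$, and (ii) follows using (7).

For (iii), take $R=F$, which contains no edge. Lemma 6(i) and (13) bound the probability by $\tilde O((pd)^{|F|}N^{-4\gamma/5})$. ∎

Call the state at time $t_*$ *good* if (7), Lemma 8, Proposition 10 and Lemma 11(i),(ii) hold for it. For the rest of this section we fix a good state.

### 5.2 The tree of walks

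For $v\in\Omega$, define a rooted tree $\mathcal T_v$ whose levels alternate between *vertex-nodes* and *edge-nodes*. The vertex-nodes are the walks from $v$. A walk ending at $u$ has one child edge-node for each edge $g\ni u$ other than its own last edge. The children of that edge-node are the $|g|-1$ extensions of the walk through $g$.

Given labels $\ell$ on the vertex-nodes, label each edge-node by the largest label of its children. An edge-node is *eligible* if its label is smaller than that of its parent. Define recursively:

* a vertex-node is *accepted* if none of its eligible children is full;
* an edge-node is *full* if all its children are accepted.

We use two labellings. In the *lifted* labelling, each walk gets the label of its last vertex. In the *independent* labelling, the walks get independent uniform labels. The labels of vertex-nodes strictly decrease along the recursion, so it terminates almost surely in both cases. For independent labels this is because a given chain of $n$ labels decreases with probability $1/n!$, while the tree grows only exponentially.

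With lifted labels, the root is accepted exactly when $v\in I$. Indeed, by induction on the label, the same equivalence holds for every vertex-node whose label is smaller than its grandparent's. The one edge omitted at such a node contains a later vertex, so it cannot cause rejection.

Now take independent labels. For $u\in g$, let $\varphi_{g,u}(s)$ be the probability that an edge-node for $g$, entered from $u$, is full and has label less than $s$. Independence of subtrees gives
$$\varphi_{g,u}(s)=\prod_{w\in g-u}\int_0^s\prod_{g'\ni w,\ g'\ne g}\big(1-\varphi_{g',w}(x)\big)\,\mathrm dx.\tag{14}$$
Put $Q_u=\prod_{g\ni u}(1-\varphi_{g,u})$. The root of $\mathcal T_v$ is accepted with probability $\int_0^1Q_v$.

Define $\theta(s)$ by $\theta(0)=t_*$ and $\theta'=a(\theta)$. Put
$$Q(s)=e^{t_*^k-\theta(s)^k}=\frac{\theta'(s)}d,\qquad\rho=\int_0^1Q=\frac{\theta(1)-t_*}d.$$
We have $\int_{t_*}^{\theta(1)}e^{t^k}\mathrm dt=1/p$ and $\int_0^{t_*}e^{t^k}\mathrm dt\le t_*/(pd)$. With (1), this gives
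$$\theta(1)=\Phi_k(1/p)+\tilde O(1/d),\qquad\theta(1)^k-t_*^k=\log d+O(\log\log N).\tag{15}$$
In particular $Q(1)\ge d^{-2}$ and $1/d\le\rho\lesssim1/d$.

**Lemma 12.** *Uniformly on $[0,1]$, we have $Q_u=(1+\tilde O(\sqrt\delta))Q$ and $\varphi_{g,u}\lesssim1/d$. Hence each root is accepted with probability $(1+\tilde O(\sqrt\delta))\rho$.*

*Proof.* Put $b(s)=\theta(s)-t_*$ and $y_u(s)=d\int_0^sQ_u-b(s)$. Work on the maximal initial interval on which $\|y\|_\infty\le\sqrt\delta$ and all $\varphi_{g,u}\le1/2$. There (14) gives $\varphi_{g,u}\lesssim1/d$. Using (14) again, and then (S1),
$$\begin{aligned}-\log Q_u&=(1+\tilde O(1/d))\sum_{g\ni u}\ \prod_{w\in g-u}\frac{b+y_w}d\\&=\theta^k-t_*^k+\sum_jb^{j-1}(G_jy)(u)+\tilde O(\delta).\end{aligned}\tag{16}$$
Since $\mathrm dy_u/\mathrm d\theta=Q_u/Q-1$, (9) gives
$$\frac{\mathrm dy}{\mathrm d\theta}=-k\theta^{k-1}\widetilde Ky-\sum_jb^{j-1}W_jy+\tilde O(\delta).$$

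The nonzero eigenvalues of $\widetilde K=\Theta^{1/2}S^2\Theta^{1/2}$ are those of $S\Theta S$. By (3), (7) and (H2), we may therefore apply (4) to $\widetilde K$. With Lemma 8, this shows that $y^\lambda=P_\lambda(\widetilde K)y$ satisfies
$$\Big\|\frac{\mathrm dy^\lambda}{\mathrm d\theta}+\lambda k\theta^{k-1}y^\lambda\Big\|_m\lesssim\delta^{1/m}\|y\|_m+N^{1/m}\delta.$$
Integrate, using $\lambda\ge0$ and $y(0)=0$, and sum over $\lambda$. We obtain
$$\sup\|y\|_m\lesssim\delta^{1/m}\sup\|y\|_m+N^{1/m}\delta,$$
so $\sup\|y\|_m=o(\sqrt\delta)$. By continuity the interval is all of $[0,1]$, and (16) gives the lemma. ∎

### 5.3 Queries and collisions

To *evaluate* an edge-node $g$, first reveal the labels of all vertex-nodes three levels below it. Then recursively evaluate its eligible grandchildren in increasing order of label, stopping as soon as one is full. The node $g$ is full exactly when none of them is.

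The *query at $v$* reveals the root's label and evaluates a dummy edge-node whose only child is the root. It decides whether the root is accepted. The set of revealed walks is closed under taking initial segments.

**Lemma 13.** *Use independent labels, independently in different trees.*

*(i) Each query reveals at most $d^{C_0}$ nodes in expectation. For each $u\in\Omega$,*
$$\sum_{v\in\Omega}\Pr(\text{the query at }v\text{ reveals a walk ending at }u)\le d^{C_0}.$$

*(ii) Suppose there is no short clash from $(u,v)$. Then the probability that the queries at $u$ and $v$ reveal both walks of some clash from $(u,v)$ is at most $d^{C_0-L}$. If $u=v$, there is just one query.*

*Proof.* Give an edge $g$ weight $(2\rho)^{|g|-1}$. Let $\operatorname{wt}(\omega)$ be the product of the weights along a walk $\omega$. By (S1) and (15), the total weight of the steps out of a given vertex $u$, or into it, is
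$$\sum_jjX_j(u)(2\rho)^j\le k2^k\big(\theta(1)^k-t_*^k+o(1)\big)\le\sigma:=k2^{k+1}\log d.$$
For a walk of length $n$, put $\psi(\omega)=d^{4k}(4k)^n\operatorname{wt}(\omega)/n!$.

Suppose $\omega'$ has the same start as $\omega$ and is no longer. Let $\omega''$ be the part of $\omega'$ after their longest common initial segment. We claim that
$$\Pr(\omega\text{ revealed})\le\psi(\omega),\qquad\Pr(\omega,\omega'\text{ both revealed})\le\psi(\omega)\psi(\omega'').\tag{17}$$

If $\omega$ is revealed, then all its edge-nodes except possibly the last are evaluated. These form a first chain. The corresponding edge-nodes of $\omega'$ that are not on the first chain form a second chain. The second chain contains all but at most two of the edge-nodes of $\omega''$.

Condition on the labels of the children of all edge-nodes in the two chains. Let $g_1,\dots,g_l$ be either chain, with labels $s_1,\dots,s_l$, and put $s_{l+1}=0$. If the chain is evaluated, then $s_1>\dots>s_l$. Moreover, no child $w$ of $g_i$ has a full child with label below $\min(\ell(w),s_{i+1})$.

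Impose this last requirement only on the children of $w$ that lie on neither chain. This omits at most two children. The remaining subtrees, over all $w$ in both chains, are disjoint and contain no conditioned label. So the requirements are independent. By Lemma 12, the requirement at $w$ has probability at most
$$2Q(\min(\ell(w),s_{i+1}))\le2Q(\ell(w))\,\frac{Q(s_{i+1})}{Q(s_i)},$$
because $Q$ is decreasing and $\ell(w)\le s_i$. Each $g_i$ has at most $k$ children, so the product of these ratios along a chain is at most $Q(1)^{-k}\le d^{2k}$.

Now integrate over the conditioned labels. If they are independent with density $Q/\rho$, and $g_i$ has $j_i$ children, then
$$\Pr(s_1>\dots>s_l)=\prod_i\frac{j_i}{j_i+\dots+j_l}\le\frac{k^l}{l!}.$$
Thus each chain contributes a factor of at most $d^{2k}(k^l/l!)\prod_i(2\rho)^{j_i}$. Restoring the at most two missing edges of a walk of length $n$ costs at most $d^{2k}$ in the weight and $4^n$ in the factorial. This proves (17); for its first inequality, use only the first chain.

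The sum of $\psi$ over all walks with a given first vertex, or a given last vertex, is at most $d^{4k}e^{4k\sigma}\le d^{C_0}$. This proves (i).

For (ii), consider clashes $(\omega,\omega')$ in which the longer walk $\omega$ has length $n>2L$, the common initial segment has length $b$, and $\omega''$ has length $n'$. If $u\ne v$, take $b=0$ and $\omega''=\omega'$; then (17) holds by independence. For given $n,n',b$ and a given starting point of $\omega$, we claim that
$$\sum\operatorname{wt}(\omega)\operatorname{wt}(\omega'')\le\sigma^{n+n'}\,d\,(2\rho)^L.$$

If $n-b\ge L$, first choose everything except the last $L$ steps of $\omega$. These steps then have prescribed ends, so Lemma 11(i) leaves at most $d$ choices, each of weight at most $(2\rho)^L$.

If $n-b<L$, then $b>L$. First choose the initial $b-L$ steps. What remains is a short clash from a single vertex. Again there are at most $d$ choices, each contributing at most $(2\rho)^L$. This proves the claim.

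By (17), the probability in (ii) is at most
$$2d^{8k+1}(2\rho)^L\sum_{n,n'}(n+1)\frac{(4k\sigma)^{n+n'}}{n!\,n'!}\le d^{8k+2-L}e^{12k\sigma}=d^{C_0-L}.\qquad∎$$

A *collision* is a pair of distinct revealed walks with the same last vertex. Deleting their common last steps produces a revealed clash.

The label of a vertex not yet revealed is uniform and independent of the past. So queries with lifted labels and queries with independent labels can be coupled to agree until the first collision.

## 6. Proof of Theorem 2

**(a)** Fix a good state. Put $T'=T\cap\Omega$ and $\xi=|T'\cap I|/|T'|$. By (7), $|T'|\ge N^\gamma$.

Choose $n=\lceil d^3\rceil$ independent uniform roots in $T'$, and run their queries in turn with lifted labels. Abandon a query in either of two cases:

* it is about to reveal a vertex already revealed, by itself or by an earlier query;
* it is about to reveal more than $d^{C_0+3}$ labels.

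Given the earlier queries, the next one can be coupled with an independently labelled query until it is abandoned. By Lemmas 11(ii) and 13, the conditional probability of abandonment is at most
$$d^{-3}+d^{C_0-L}+d^{-3}+\frac{n\,d^{C_0+3}\,d^{C_0}}{|T'|}=O(d^{-3}).$$
The four terms account for a root with a short clash, any other collision within the query, excessive size, and meeting an earlier query.

Put $\alpha=\delta^{1/3}$. By Lemma 12, the query accepts or is abandoned with conditional probability at most $(1+\alpha)\rho$. It rejects or is abandoned with conditional probability at most $1-(1-\alpha)\rho$. Completed queries give the correct answer, so
$$\mathbb E\,\xi^n\le\big((1+\alpha)\rho\big)^n,\qquad\mathbb E(1-\xi)^n\le\big(1-(1-\alpha)\rho\big)^n.$$
Markov's inequality gives $\Pr(|\xi-\rho|>2\alpha\rho)\le2e^{-\alpha\rho n}$. With (7), it follows that w.o.p.
$$|T'\cap I|=(1+O(\alpha))\,p|T|\,(\theta(1)-t_*).$$

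Before time $t_*$, the count $|T\cap I_t|$ has unit jumps and drift $|T\cap\Omega_t|/a=(1+\tilde O(\sqrt\delta))p|T|$. By Lemma 4, its martingale part is w.o.p. $\tilde O(\sqrt{p|T|})$. So $|T\cap I_{t_*}|=(1+O(\alpha))p|T|t_*$. Adding the two counts and using (15) proves (a).

**(b)** For $e\in F$, let $\Psi_e(t)$ equal $1$ if $e$ is chosen, $(\theta(1)-t)/a(t)$ if $e$ is open, and $0$ otherwise. Put $\Psi=\prod_{e\in F}\Psi_e$. Then $0\le\Psi\le1$ and $\Psi(0)=(p\theta(1))^{|F|}$. At time $t_*$, each open vertex has factor $\rho$.

Consider a good state with no short clash between vertices of $F\cap\Omega$. The queries at these vertices have a collision with probability $O(d^{C_0-L})=O(d^{-3}\rho^{f_0})$. By Lemma 12 and the coupling, the conditional probability that $F\subseteq I$ is $(1+\tilde O(\sqrt\delta))\Psi(t_*)$. Proposition 10 and Lemma 11(iii) now give
$$\Pr(F\subseteq I)=(1+\tilde O(\sqrt\delta))\,\mathbb E\Psi(\tau)+O(N^{-\gamma/2}p^{|F|}).\tag{18}$$

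By the computation in Lemma 6(i), the drift of $\Psi$ before $\tau$ is $O(\delta)\Psi$ minus a nonnegative correction. In particular $\mathbb E\Psi(\min(t,\tau))\le2\Psi(0)$.

The correction arises only when choosing one vertex of $F$ would remove another from $\Omega_t$. It is therefore nonzero only if $F=A\cup B$ with $A\subseteq I_t$ and $B\subseteq\Omega_t$, and some edge $h$ has $|h\cap F|\ge2$ and $h\setminus F\subseteq I_t$. Its size is then $\tilde O(a^{-|B|})$. As $F$ is independent, $h$ is exceptional for $F$. By Lemmas 3 and 6(i), the expected correction at any time is
$$\lesssim\sum_{A,B}a^{-|B|}p^{|A|}q^{|B|}N^{-\gamma}=O(p^{|F|}N^{-\gamma}).$$
Hence $\mathbb E\Psi(\tau)=(1+\tilde O(\delta))\Psi(0)$. Now (15) and (18) prove (b). ∎

## 7. Applications

### Forbidden graphs and hypergraphs

Let $s\ge2$. Let $H$ be an $s$-uniform hypergraph with $v$ vertices, $r\ge3$ edges and minimum degree at least $2$. Suppose it is *strictly $s$-balanced*: every proper subhypergraph with $\ell\ge2$ edges and $v'$ vertices satisfies
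$$\frac{\ell-1}{v'-s}<\frac{r-1}{v-s}.$$
Strictly 2-balanced graphs have minimum degree at least $2$, so they are included.

Let $V$ consist of the $s$-subsets of $[n]$, and let the edges of $\mathcal H$ be the edge sets of copies of $H$. Then
$$D=\frac{r\,s!\,(n-s)!}{\operatorname{aut}(H)\,(n-v)!}.$$

*Condition (H1).* A set of $\ell$ edges spanning $v'$ vertices lies in $O(n^{v-v'})$ copies of $H$. Multiplying by $p^{r-\ell}$ gives
$$O\big(n^{-(v'-s)+(\ell-1)(v-s)/(r-1)}\big).$$
If $2\le\ell<r$ and the set lies in some copy, the exponent is negative by strict balance.

Next suppose $A+e$ and $A+e'$ are copies of $H$, with $e\neq e'$. By the degree condition, $A$ spans all vertices of both copies. Its vertex set therefore contains $e\cup e'$, and so $\Gamma=O(n^{v-s-1})=O(D/n)$.

*Condition (H2).* The entry $K(e,f)$ depends only on $|e\cap f|$. So $K$ acts as a scalar on each of the $s+1$ eigenspaces of the Johnson scheme. For $0\le l\le s$, the $l$th eigenspace is spanned by the functions
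$$e\mapsto\prod_{i=1}^l\big(\mathbf 1[x_i\in e]-\mathbf 1[y_i\in e]\big),$$
where all $x_i,y_i$ are distinct. Evaluate at a set $e$ containing every $x_i$ and no $y_i$. Up to $O(1/n)$, the eigenvalue is the probability that one step of $K$ retains $x_1,\dots,x_l$. This probability is the average of $\binom{|g\cap g'|}{l}/\binom sl$ over pairs of distinct edges $g,g'$ of $H$. It is a constant in $[0,1]$, so (H2) holds.

Theorem 2 now gives the following. Earlier bounds for hypergraphs, in [1, 9], differed by logarithmic factors.

**Corollary 14.** *For every such $H$ there is $c>0$ such that w.o.p. the $H$-free process ends with $(1+O(n^{-c}))\pi\binom ns$ edges.*

**Proof of Theorem 1.** The graph $H$ properly contains a two-edge path, so $m_2(H)>1$. After decreasing $\gamma$, Theorem 2(a) applies to the set $T$ of pairs containing a given vertex. A union bound gives the degrees. The formula for $e(G)$ follows from (1) and $D\sim2e_Hn^{v_H-2}/\operatorname{aut}(H)$.

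Theorem 2(b) gives $\Pr(F\subseteq G)\sim\pi^{e_F}$. If some $J\subseteq F$ has $e_J/v_J>m_2(H)$, then the expected number of copies of $J$ tends to zero.

Otherwise $n^{v_J}\pi^{e_J}\to\infty$ for every $J\subseteq F$ with an edge. When $e_J/v_J=m_2(H)$, this is due to the logarithmic factor in $\pi$. The union of two copies of $F$ either contains $H$, and so never occurs, or is covered by Theorem 2(b). Hence the second moment of the number of copies is at most $1+o(1)$ times its value in $G(n,\pi)$. That value is $1+o(1)$ times the square of the mean. Chebyshev's inequality completes the proof. ∎

### Arcs and progressions

If all pairs of vertices have the same codegree, then $K$ has eigenvalues $1$ and $-1/(N-1)$, so (H2) is automatic.

For collinear triples in any projective plane of order $q$, we have $D=(q+1)\binom q2$, $\Delta_2=q-1$ and $\Gamma=\binom{q-1}2$. So w.o.p. the random greedy complete arc has size
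$$\sqrt{q\,\big(3\log q+\log\log q+\log3+o(1)\big)}.$$

For $r$-term arithmetic progressions in $\mathbb Z_N$, with $N$ a large prime, the codegrees are equal by affine symmetry. Here $D=r(N-1)/2$ and $\Delta_\ell,\Gamma=O(1)$. So w.o.p. the random greedy progression-free set has size
$$(1+o(1))\,N\left(\frac{2\log N}{r(r-1)N}\right)^{1/(r-1)}.$$
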